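\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Ex}{\mathsf{E}}
\newcommand{\Pb}{\mathsf{P}}
\newcommand{\eps}{\varepsilon}

\title[The anisotropic Ornstein non-inequality]
{Dilations, translations and the anisotropic Ornstein non-inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $T_1,\dots,T_m$ be constant coefficient differential operators which are homogeneous of the same degree with respect to anisotropic dilations of $\R^d$. We prove that $T_1$ is dominated in $L_1$ by the other operators only if it is their linear combination, as conjectured by Kazaniecki, Stolyarov and Wojciechowski. Using sums of dilations and translations, we show that every vector function with zero mean, after taking its tensor product with a suitable probability density, is approximately distributed as the homogeneous gradient of a test function. The non-inequality follows for systems, on all homogeneous groups, and in symmetric spaces with a trivial Boyd index. As an application, we find all constant coefficient differential operators that act boundedly from an anisotropic Sobolev space $W_1^S(\R^d)$ into $L_1$.
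\end{abstract}

\maketitle

\section{Introduction}\label{Intro}

Let $T_1,\dots,T_m$ be differential operators on $\R^d$ with constant coefficients, all homogeneous of the same order. By a classical theorem of Ornstein \cite{Or}, the estimate
\begin{equation}\label{main1}
\|T_1u\|_{L_1}\le C\sum_{j=2}^m\|T_ju\|_{L_1},\qquad u\in C_0^\infty(\R^d),
\end{equation}
holds only if $T_1$ is a linear combination of $T_2,\dots,T_m$. This ``non-inequality'' accounts for the failure of the Calder\'on--Zygmund and Korn inequalities in $L_1$. Conti, Faraco and Maggi \cite{CFM} treated several cases by means of laminates (see also \cite{FG}). Kirchheim and Kristensen \cite{KK} derived a general version for systems from a property of rank-one convex functions that are homogeneous of degree one.

Many operators, the heat operator among them, become homogeneous only when the variables are given different weights. Fix positive numbers $\gamma_1,\dots,\gamma_d,k$, and suppose that every derivative $\partial^\alpha$ occurring in $T_1,\dots,T_m$ satisfies
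\begin{equation}\label{main2}
\gamma_1\alpha_1+\dots+\gamma_d\alpha_d=k.
\end{equation}
Kazaniecki, Stolyarov and Wojciechowski \cite{KSW} conjectured that Ornstein's theorem remains true in this setting, and they proved it when all the orders $|\alpha|$ have the same parity. Kazaniecki and Wojciechowski \cite{KW} used Riesz products to obtain quantitative non-inequalities for single derivatives whose multi-indices are in a special position. To our knowledge, the general case has remained open. The parity assumption is tied to the method. On a plane wave, derivatives of even and of odd order are out of phase, so the vector formed by them runs over an ellipse instead of a segment, and the usual source of convexity is lost.

In this paper we prove the conjecture in full. We phrase the proof in terms of a fact that Astashkin and Terekhin \cite{AT} used in their study of representing systems (see also \cite{AMS}): a disjoint sum of dilations and translations of a function is equimeasurable with the tensor product of this function and the step function of the coefficients. We apply it to the vector function $\nabla u$ formed by all the derivatives satisfying \eqref{main2}. An iteration of tensor products then gives Theorem~\ref{t1}. It states that for \emph{every} vector function $h$ with zero mean there is a scalar probability density $g$ such that the distribution of $g\otimes h$ is as close as we please to that of some $\nabla u$. The factor $g$ is invisible to the $L_1$-norm, so no estimate in $L_1$ can distinguish gradients from arbitrary functions with zero mean.

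From this we deduce the main result, Theorem~\ref{t2}: an $L_1$-estimate between two homogeneous systems of the same degree holds only if it holds pointwise, and with the same constant. The conjecture is Corollary~\ref{c1}. The proof does not use commutativity, and so we give it for left-invariant operators on an arbitrary homogeneous group. For example, on the Heisenberg group a function may have an integrable symmetrized horizontal Hessian although its vertical derivative is not a measure (Corollary~\ref{c3}).

In Theorem~\ref{t3} the same tensor products extend the result to every symmetric space which has a trivial Boyd index and is separable or has the Fatou property. For quasi-elliptic systems this condition on the indices is sharp (Corollary~\ref{c4}). Earlier results of this kind concern Korn type inequalities in Orlicz spaces \cite{BD,Ci}.

In Theorem~\ref{t4} we drop homogeneity and determine which derivatives of functions from an anisotropic Sobolev space $W_1^S(\R^d)$ must be integrable. The answer is the geometric condition that Boman \cite{Bo} found for the uniform norm.

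The Appendix contains a version of the main result for general homogeneous integrands, a comparison with the methods of \cite{KK,KSW}, and a case that our method does not cover.

\section{Preliminaries}\label{Prel}

\textbf{2a. Homogeneous groups and homogeneous operators.}
We refer to \cite[Chapter~1]{FS} for the facts listed here. Given positive weights $\gamma=(\gamma_1,\dots,\gamma_d)$, put
$$
\delta_rx=(r^{\gamma_1}x_1,\dots,r^{\gamma_d}x_d),\quad r>0,\qquad q=\gamma_1+\dots+\gamma_d.
$$
A \emph{homogeneous group} $\G$ is a simply connected nilpotent Lie group, identified with $\R^d$ by exponential coordinates, for which all the maps $\delta_r$ are automorphisms. Lebesgue measure, denoted by $|\cdot|$, is invariant under left and right translations. The left-invariant vector fields $D_1,\dots,D_d$ that coincide with $\partial_1,\dots,\partial_d$ at the origin have the form
\begin{equation}\label{fields}
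D_i=\partial_i+\sum_{m=1}^dp_{im}(x)\partial_m,
\end{equation}
where $p_{im}$ are polynomials with $p_{im}(0)=0$. For test functions we have $D_i(u\circ\delta_r)=r^{\gamma_i}(D_iu)\circ\delta_r$ and $\int D_iu\,dx=0$. By the Poincar\'e--Birkhoff--Witt theorem, the monomials $D^\alpha=D_1^{\alpha_1}\cdots D_d^{\alpha_d}$ form a basis in the space of left-invariant differential operators. A reader interested only in \eqref{main1} may take $\G=(\R^d,+)$ and $D_i=\partial_i$ throughout.

We fix $n\in\mathbb{N}$ and $k>0$ such that the finite set
$$
\Lambda=\{\alpha\in\Z_+^d:\langle\gamma,\alpha\rangle=k\}
$$
is nonempty. Let $\mathscr I=\Lambda\times\{1,\dots,n\}$, and let $E=\R^{\mathscr I}$ be the Euclidean space with unit vectors $e_j$, $j\in\mathscr I$. Unless stated otherwise, test functions take values in $\R^n$. The \emph{homogeneous gradient} of $u=(u_1,\dots,u_n)$ is the $E$-valued function
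$$
\nabla u=(D^\alpha u_l)_{(\alpha,l)\in\mathscr I}.
$$
For $J\subset\mathscr I$, we write $\nabla_Ju$ for its projection onto $\R^J$. Since $0\notin\Lambda$, we have $\int\nabla u\,dx=0$. Moreover, $\nabla u(0)$ can be any vector of $E$, because a left-invariant operator whose output always vanishes at the origin is zero.

Every left-invariant differential operator that is homogeneous of degree $k$ has the form $u\mapsto A\nabla u$, where $A$ is a linear map from $E$ into a finite-dimensional normed space. Norms in such spaces are also denoted by $|\cdot|$. Complex functions and coefficients are covered by identifying $\mathbb C$ with $\R^2$.

A \emph{box} is a product of $d$ bounded nonempty open intervals. We put $\Omega=(-1/2,1/2)^d$.

\textbf{2b. Distributions and the tensor product.}
It is convenient to treat measurable functions as random vectors. A function on an open set of finite measure is then considered with respect to the normalized Lebesgue measure on this set. We write $\Ex$ for the mean and $\Pb$ for probability. The \emph{Kantorovich distance} between integrable random vectors is
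$$
\varrho(\xi,\eta)=\inf\Ex|\tilde\xi-\tilde\eta|,
$$
where $\tilde\xi$ and $\tilde\eta$ are defined on a common probability space and are distributed as $\xi$ and $\eta$. This is a metric on distributions \cite[Chapter~6]{Vi}. The distance between two mixtures with the same weights does not exceed the weighted sum of the distances between their components. For every Lipschitz function $F$,
\begin{equation}\label{lip}
|\Ex F(\xi)-\Ex F(\eta)|\le \operatorname{Lip}(F)\,\varrho(\xi,\eta).
\end{equation}
We shall also use the gluing lemma \cite[Chapter~1]{Vi} in the following form. If $\xi$ and $\eta$ are functions of random vectors $\xi_1$ and $\eta_1$, respectively, then every coupling of $\xi$ and $\eta$ comes from a coupling of $\xi_1$ and $\eta_1$.

The \emph{tensor product} of a scalar function $g$ and a scalar or vector function $h$ is $(g\otimes h)(s,t)=g(s)h(t)$. In other words, it is the product of independent copies of $g$ and $h$. If $F$ is continuous and \emph{positively homogeneous}, that is, $F(tv)=tF(v)$ for $t\ge0$, then
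\begin{equation}\label{invis}
\Ex F(g\otimes h)=\Ex F(h)\qquad\text{whenever } g\ge0 \text{ and } \Ex g=1.
\end{equation}

\textbf{2c. Symmetric spaces.}
A Banach lattice $X$ of measurable functions on $[0,1]$ is \emph{symmetric} if the conditions $y\in X$ and $x^*\le y^*$ imply $x\in X$ and $\|x\|_X\le\|y\|_X$. Here $x^*$ is the decreasing rearrangement of $|x|$; see \cite{KPS,LT}. We always assume that $X$ is separable or has the Fatou property. For a scalar or vector function $f$ on $\Omega$, or on another probability space, we put $\|f\|_X=\|\,|f|^*\|_X$.

The operators $\sigma_tx(s)=x(s/t)\chi_{[0,\min(1,t)]}(s)$ satisfy $\|\sigma_t\|_{X\to X}\le\max(1,t)$. Under our assumption, their norms can be computed on nonnegative simple functions. The \emph{Boyd indices} $\mu_X\le\nu_X$ are the limits of $\ln\|\sigma_t\|/\ln t$ as $t\to0$ and $t\to\infty$, respectively. They lie in $[0,1]$, and we say that $X$ \emph{has a trivial Boyd index} if $\mu_X=0$ or $\nu_X=1$. Since $\|\sigma_{t^m}\|\le\|\sigma_t\|^m$, in the first case $\|\sigma_t\|=1$ for all $t\le1$, and in the second case $\|\sigma_t\|=t$ for all $t\ge1$.

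\textbf{2d. Dilations and translations.}
For $a\in\G$ and $r>0$ let
$$
V_{a,r}u(x)=r^ku\bigl(\delta_{1/r}(a^{-1}x)\bigr).
$$
The factor $r^k$ is chosen so that
\begin{equation}\label{copy}
\nabla V_{a,r}u(x)=(\nabla u)\bigl(\delta_{1/r}(a^{-1}x)\bigr).
\end{equation}
Also, for every multi-index $\alpha$,
\begin{equation}\label{lower}
\|D^\alpha(r^{-q}V_{a,r}u)\|_{L_1(\G)}=r^{k-\langle\gamma,\alpha\rangle}\|D^\alpha u\|_{L_1(\G)}.
\end{equation}
A covering argument of Vitali type takes the place of the dyadic partitions of \cite{AT}.

\begin{lemma}\label{l1}
Let $Q$ be a box, $w\in C_0^\infty(Q)$, and $\theta>0$. Every nonempty open set $U$ of finite measure carries a function $u\in C_0^\infty(U)$ with the following property. On a subset of $U$ of measure at least $(1-\theta)|U|$, the function $\nabla u$ has the same normalized distribution as $\nabla w$ on $Q$, and elsewhere it vanishes.
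\end{lemma}

\begin{proof}
Put $K=\overline Q$ and take a compact set $K_0\subset U$ with $|K_0|\ge|U|/2$. For small $r$ we have $K_0\,\delta_rK\subset U$. Choose a maximal family $a_1,\dots,a_N\in K_0$ for which the sets $a_i\delta_rK$ are disjoint. By maximality, $K_0$ is covered by the sets $a_i\delta_r(KK^{-1})$. Hence the total measure of the sets $a_i\delta_rK$ is
$$
Nr^q|K|\ge c|U|,\qquad c=\frac{|K|}{2|KK^{-1}|}.
$$
The rest of $U$ is open, and we can repeat the procedure there. After finitely many rounds we get disjoint sets $a_i\delta_{r_i}K\subset U$ of total measure at least $(1-\theta)|U|$. By \eqref{copy}, the function $u=\sum_iV_{a_i,r_i}w$ is as required.
\end{proof}

\section{Distributions of homogeneous gradients}\label{Distr}

\begin{definition}\label{d1}
Let $J\subset\mathscr I$. An integrable random vector $\xi$ with values in $\R^J$ is called $J$-attainable if for every $\eps>0$ there are a box $Q$ and a function $u\in C_0^\infty(Q)$ such that $\varrho(\nabla_Ju,\xi)<\eps$, where $\nabla_Ju$ is considered on $Q$.
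\end{definition}

By Lemma~\ref{l1}, the box $Q$ can be prescribed in advance. The class of $J$-attainable vectors contains zero and is closed under multiplication by real numbers and under limits with respect to $\varrho$. The next lemma is the form in which we use the link between sums of dilations and translations and tensor products.

\begin{lemma}\label{l2}
Let $\xi$ and $\eta$ be $J$-attainable, and let $c$ be a bounded real random variable. If $\eta$ is independent of the pair $(\xi,c)$, then $\xi+c\eta$ is $J$-attainable.
\end{lemma}

\begin{proof}
Approximating $c$ uniformly by functions of $c$, we may assume that it takes finitely many values $c_m$. Fix $\eps>0$ and choose $u\in C_0^\infty(\Omega)$ with $\varrho(\nabla_Ju,\xi)<\eps$. By the gluing lemma, we may assume that there is a random point $z$, uniformly distributed in $\Omega$, such that
$$
\Ex|\nabla_Ju(z)-\xi|<\eps
$$
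and $\eta$ is independent of $(z,\xi,c)$.

Divide $\Omega$, up to a null set, into finitely many cubes $Q_i$ on each of which $\nabla_Ju$ differs from a constant vector $v_i$ by less than $\eps$. Let $v(x)=v_i$ for $x\in Q_i$. Then $\Ex|v(z)-\xi|<2\eps$. Cut each $Q_i$ into boxes $Q_{im}$ with
$$
|Q_{im}|=\Pb(z\in Q_i,\ c=c_m),
$$
omitting the pairs for which this number is zero. Since $c_m\eta$ is attainable, there are functions $w_{im}\in C_0^\infty(Q_{im})$ with $\varrho(\nabla_Jw_{im},c_m\eta)<\eps$.

Put $w=u+\sum_{i,m}w_{im}$. The restriction of $\nabla_Jw$ to $Q_{im}$ is at distance at most $2\eps$ from $v_i+c_m\eta$. The mixture of the distributions of the latter vectors with the weights $|Q_{im}|$ is the distribution of $v(z)+c\eta$. Thus $\varrho(\nabla_Jw,\xi+c\eta)<4\eps$.
\end{proof}

In general a coordinate of $\nabla u$ cannot be made to oscillate alone by a single wave. However, in every set of coordinates there is one that can, provided the coordinates outside this set are ignored.

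\begin{lemma}\label{l3}
Every nonempty set $J\subset\mathscr I$ contains an index $j$ such that $\psi e_j$ is $J$-attainable for every bounded real random variable $\psi$ with $\Ex\psi=0$.
\end{lemma}

\begin{proof}
Choose $\omega\in[1,2)^d$ so that the numbers $\langle\omega,\beta\rangle$, $\beta\in\Lambda$, are distinct. This only requires avoiding finitely many hyperplanes. Let $j=(\alpha,l)$ be an element of $J$ with the largest value of $\langle\omega,\alpha\rangle$.

We first show that $(\partial^\alpha\phi)e_j$, considered on $\Omega$, is $J$-attainable for every scalar $\phi\in C_0^\infty(\Omega)$. For $s>1$ put $\pi_sx=(s^{\omega_1}x_1,\dots,s^{\omega_d}x_d)$. By \eqref{fields}, in the variables $y=\pi_sx$ we have
$$
s^{-\omega_i}D_i=\frac{\partial}{\partial y_i}+\sum_{m=1}^ds^{\omega_m-\omega_i}p_{im}(\pi_s^{-1}y)\frac{\partial}{\partial y_m}.
$$
As $p_{im}$ has no constant term, all the coefficients of the polynomial $y\mapsto p_{im}(\pi_s^{-1}y)$ are $O(s^{-1})$. Also $\omega_m-\omega_i<1$. So the polynomials in the last sum tend to zero coefficientwise as $s\to\infty$. Consequently, for every $\beta$,
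\begin{equation}\label{limit}
s^{-\langle\omega,\beta\rangle}\bigl(D^\beta(\phi\circ\pi_s)\bigr)(\pi_s^{-1}y)\to\partial^\beta\phi(y)\quad\text{uniformly in } y\in\Omega.
\end{equation}
Let $u_s$ be the test function on the box $\pi_s^{-1}\Omega$ whose $l$-th component is $s^{-\langle\omega,\alpha\rangle}\phi\circ\pi_s$ and whose other components vanish. If $(\beta,l)\in J$ and $\beta\ne\alpha$, then $\langle\omega,\beta\rangle<\langle\omega,\alpha\rangle$. Hence \eqref{limit} shows that $(\nabla_Ju_s)\circ\pi_s^{-1}$ converges uniformly to $(\partial^\alpha\phi)e_j$. Since $\pi_s$ preserves the normalized measures, the claim follows.

It remains to approximate the distribution of $\psi$ by that of $\partial^\alpha\phi$. Realizing $\psi$ on $[0,1]$ and approximating it in $L_1$, we may assume that it is a smooth $1$-periodic function with zero mean. Let $\Psi$ be a smooth periodic function whose derivative of order $|\alpha|$ is $\psi$. For $N\in\mathbb N$, the function $\psi_N(y)=\psi(N(y_1+\dots+y_d))$ on $\Omega$ is distributed as $\psi$. If $\chi\in C_0^\infty(\Omega)$ and
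$$
\phi(y)=N^{-|\alpha|}\chi(y)\Psi(N(y_1+\dots+y_d)),
$$
then $\partial^\alpha\phi=\chi\psi_N+O(N^{-1})$ uniformly. Taking first $\chi$ close to $1$ in $L_1(\Omega)$ and then $N$ large, we make $\|\partial^\alpha\phi-\psi_N\|_{L_1(\Omega)}$ arbitrarily small.
\end{proof}

We can now show that, up to a scalar tensor factor, having zero mean is the only restriction on the distribution of a homogeneous gradient that survives in the metric $\varrho$.

\begin{theorem}\label{t1}
Let $h\in L_1([0,1];E)$, $\int_0^1h(t)\,dt=0$, and let $\eps>0$. Then there are a bounded function $g\ge0$ on $[0,1]$ with $\int_0^1g(t)\,dt=1$ and a function $u\in C_0^\infty(\Omega)$ such that
$$
\varrho(\nabla u,\,g\otimes h)<\eps.
$$
\end{theorem}

\begin{proof}
Since $\varrho(g\otimes h,g\otimes\tilde h)\le\|h-\tilde h\|_{L_1}$, it suffices to treat bounded $h$. We prove the statement with $\nabla_J$ and $\R^J$ in place of $\nabla$ and $E$, by induction on the number of elements of $J$. For $J=\emptyset$ take $g=1$ and $u=0$.

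Let $J\ne\emptyset$, let $j$ be given by Lemma~\ref{l3}, and put $e=e_j$ and $J'=J\setminus\{j\}$. A prime will denote the projection onto $\R^{J'}$. Let $h$ be a bounded $\R^J$-valued function with zero mean. The induction hypothesis gives $g$ and $u$ with $\varrho(\nabla_{J'}u,g\otimes h')<\eps$. By the gluing lemma, we can realize $g$, $h$ and a random vector $f$, distributed as $\nabla_Ju$, on one probability space so that $g$ and $h$ are independent and $\Ex|f'-gh'|<\eps$. Thus
\begin{equation}\label{split}
f=gh+\zeta e+\Delta,\qquad \Ex|\Delta|<\eps,
\end{equation}
where $\Delta=f'-gh'$ and $\zeta$ is the $j$-th coordinate of $f-gh$. The variable $\zeta$ is bounded, and $\Ex\zeta=0$ because $\Ex f=0$ and $\Ex(gh)=0$. Fix $M>\|\zeta\|_\infty$. We have no control over the size of $M$, and our task is to get rid of the term $\zeta e$.

Take $N\in\mathbb N$ and $0<\kappa<1$. Let $(f_i,g_i,h_i,\zeta_i,\Delta_i)$, $1\le i\le N$, be independent copies of $(f,g,h,\zeta,\Delta)$. Let $b_1,\dots,b_N$ be independent of them and of each other, with
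$$
\Pb(b_i=1/\kappa)=\kappa,\qquad \Pb(b_i=0)=1-\kappa.
$$
Define
$$
W_0=1,\qquad W_i=\prod_{m=1}^i\Bigl(1+\frac{\zeta_m}{M}\Bigr)b_m.
$$
These variables are bounded and nonnegative, and $\Ex W_i=1$. Next, put $\xi_0=0$ and
\begin{equation}\label{rec}
\xi_i=\xi_{i-1}+W_{i-1}f_i+W_{i-1}(M+\zeta_i)(b_i-1)e,\qquad 1\le i\le N.
\end{equation}

Each $\xi_i$ is $J$-attainable. Indeed, suppose this is true of $\xi_{i-1}$. The vector $f_i$ is attainable and independent of $(\xi_{i-1},W_{i-1})$, so Lemma~\ref{l2} applies to the sum of the first two terms in \eqref{rec}. The vector $(b_i-1)e$ is attainable by Lemma~\ref{l3}, and it is independent of the pair formed by this sum and $W_{i-1}(M+\zeta_i)$. A second application of Lemma~\ref{l2} shows that $\xi_i$ is attainable.

Substituting \eqref{split} into \eqref{rec}, we get
$$
\xi_i-\xi_{i-1}=W_{i-1}(g_ih_i+\Delta_i)+M(W_i-W_{i-1})e.
$$
The last terms telescope:
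$$
\xi_N=\sum_{i=1}^NW_{i-1}g_ih_i+\sum_{i=1}^NW_{i-1}\Delta_i+M(W_N-1)e.
$$
Since $W_{i-1}$ is independent of $\Delta_i$, it follows that
\begin{equation}\label{err1}
\Ex\Bigl|\frac{\xi_N}{N}-\frac1N\sum_{i=1}^NW_{i-1}g_ih_i\Bigr|\le\eps+\frac{2M}{N}.
\end{equation}

It remains to check that for small $\kappa$ the sum in \eqref{err1} is close to a tensor product. Let $\tau$ be the first index $i$ with $b_i=0$, and let $\tau=\infty$ if there is no such index. Put
$$
G=\frac{1}{N(1-\kappa)}\sum_{i=1}^NW_{i-1}g_i\chi_{\{b_i=0\}},\qquad H=h_{\min(\tau,N)}.
$$
Then $G$ is bounded, $G\ge0$ and $\Ex G=1$. Only the term with $i=\tau$ in this sum can be nonzero, because $b_i\ne0$ for $i<\tau$ and $W_{i-1}=0$ for $i>\tau$.

Fix the values of $b_1,\dots,b_N$. If $\tau=i\le N$, then $G$ is a function of $(\zeta_1,\dots,\zeta_{i-1},g_i)$, and $H=h_i$ is independent of this vector. If $\tau=\infty$, then $G=0$. In both cases $H$ is conditionally independent of $G$ and conditionally distributed as $h$. Hence $G$ and $H$ are independent, and $GH$ is distributed as $G\otimes h$. Moreover,
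$$
\frac1N\sum_{i=1}^NW_{i-1}g_ih_i=(1-\kappa)GH+\frac1N\sum_{i=1}^NW_{i-1}g_ih_i\chi_{\{b_i\ne0\}},
$$
and the $L_1$-norm of the last term is at most $\kappa\,\Ex|h|$. As $\Ex|GH|=\Ex|h|$, together with \eqref{err1} this yields
$$
\varrho\Bigl(\frac{\xi_N}{N},\,G\otimes h\Bigr)\le\eps+\frac{2M}{N}+2\kappa\,\Ex|h|.
$$
For large $N$ and small $\kappa$ the right-hand side is less than $2\eps$. Since $\xi_N/N$ is $J$-attainable, there is $\tilde u\in C_0^\infty(\Omega)$ with $\varrho(\nabla_J\tilde u,G\otimes h)<2\eps$. Replacing $G$ by its decreasing rearrangement on $[0,1]$ completes the induction step.
\end{proof}

\section{Non-inequalities for homogeneous operators in $L_1$}\label{L1}

In this section and the next one, $A:E\to Y$ and $B:E\to Z$ are linear maps into finite-dimensional normed spaces. The following is the main result of the paper.

\begin{theorem}\label{t2}
Let $\G$ be a homogeneous group and $C>0$. The following conditions are equivalent:

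(i) $\|B\nabla u\|_{L_1}\le C\|A\nabla u\|_{L_1}$ for all $u\in C_0^\infty(\Omega)$;

(ii) $|Bv|\le C|Av|$ for all $v\in E$.

\noindent In particular, (i) holds with some constant if and only if $B=LA$ for a linear map $L:Y\to Z$.
\end{theorem}

\begin{proof}
The implication $(ii)\Rightarrow(i)$ is obvious.

$(i)\Rightarrow(ii)$. The function $F(v)=C|Av|-|Bv|$ is Lipschitz, even and positively homogeneous. Given $v\in E$, let $h$ take the values $v$ and $-v$ on sets of measure $1/2$, and let $g$ and $u$ be given by Theorem~\ref{t1}. By (i), \eqref{lip} and \eqref{invis},
$$
0\le\int_\Omega F(\nabla u)\,dx\le\Ex F(g\otimes h)+\eps\operatorname{Lip}(F)=F(v)+\eps\operatorname{Lip}(F).
$$
Letting $\eps\to0$, we obtain (ii).

Finally, (ii) holds with some constant exactly when $\ker A\subset\ker B$, that is, when $B=LA$.
\end{proof}

In the commutative scalar case we obtain the conjecture of \cite{KSW}.

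\begin{corollary}\label{c1}
Let $T_1,\dots,T_m$ be differential operators on $\R^d$ with constant real or complex coefficients, involving only derivatives that satisfy \eqref{main2}. Then \eqref{main1} holds for all real, respectively complex, test functions if and only if $T_1$ is a linear combination of $T_2,\dots,T_m$.
\end{corollary}

\begin{proof}
Regard the operators as linear functionals on $\R^\Lambda$ or $\mathbb C^\Lambda$. Apply Theorem~\ref{t2} to $B=T_1$ and $A=(T_2,\dots,T_m)$, with the sum of the moduli as the norm in $Y$. If \eqref{main1} holds, then $T_1$ vanishes on the common kernel of $T_2,\dots,T_m$, and so it belongs to their linear span. The converse is trivial.
\end{proof}

For instance, $\partial_1^4\partial_2^2$ is not dominated in $L_1(\R^2)$ by the four derivatives $\partial_1^8$, $\partial_1^6\partial_2$, $\partial_1^2\partial_2^3$, $\partial_2^4$. Here $\gamma=(1,2)$, $k=8$, and orders of both parities occur.

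Terms of lower degree and variable coefficients do not change the conclusion.

\begin{corollary}\label{c2}
Let $U\subset\G$ be open. Let $P$ and $R$ be linear combinations of the operators $D^\alpha$, $\langle\gamma,\alpha\rangle\le k$, with continuous matrix coefficients on $U$, and let $A(x)\nabla$ and $B(x)\nabla$ be their parts of degree $k$. Suppose that
$$
\|Ru\|_{L_1}\le C\|Pu\|_{L_1}+C'\sum_{\langle\gamma,\alpha\rangle<k}\|D^\alpha u\|_{L_1},\qquad u\in C_0^\infty(U).
$$
Then $|B(a)v|\le C|A(a)v|$ for all $a\in U$ and $v\in E$.
\end{corollary}

\begin{proof}
Apply the inequality to $r^{-q}V_{a,r}u$ with $u\in C_0^\infty(\Omega)$, and let $r\to0$. By \eqref{copy}, \eqref{lower} and the continuity of the coefficients, the limit is condition (i) of Theorem~\ref{t2} for $A(a)$ and $B(a)$.
\end{proof}

\begin{corollary}\label{c3}
Suppose that $B$ is not of the form $LA$. Then there is a compactly supported function $u$ on $\G$ such that $A\nabla u$ and all $D^\alpha u$ with $\langle\gamma,\alpha\rangle<k$ are integrable, while the distribution $B\nabla u$ is not a locally finite measure.
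\end{corollary}

\begin{proof}
Take disjoint boxes $Q_i\subset\Omega$, $i\in\mathbb N$. By Theorem~\ref{t2} and \eqref{lower} with small $r$, there are $w_i\in C_0^\infty(Q_i)$ such that
$$
\|B\nabla w_i\|_{L_1(\G)}=1,\qquad
\|A\nabla w_i\|_{L_1(\G)}+\sum_{\langle\gamma,\alpha\rangle<k}\|D^\alpha w_i\|_{L_1(\G)}\le2^{-i}.
$$
Put $u=\sum_iw_i$. The required derivatives of $u$ are integrable, and $B\nabla u$ has variation $1$ on each $Q_i$.
\end{proof}

On the Heisenberg group we have $\gamma=(1,1,2)$ and $D_3=[D_1,D_2]$. The operator $D_3$ is not a linear combination of $D_1^2$, $D_2^2$ and $D_1D_2+D_2D_1=2D_1D_2-D_3$. So Corollary~\ref{c3} with $k=2$ gives the example announced in Section~\ref{Intro}.

\section{Non-inequalities in symmetric spaces}\label{Sym}

If a symmetric space has a trivial Boyd index, then tensor products with suitable functions turn its norm into that of $L_1$ or $L_\infty$. This is essentially known (cf. \cite[Section~2.b]{LT} and \cite[Section~2b]{AT}), and we include a proof of the form we need.

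\begin{lemma}\label{l4}
Suppose that $\mu_X=0$ and $p=\infty$, or that $\nu_X=1$ and $p=1$. Then there are nonnegative simple functions $y_N$ on $[0,1]$ such that
$$
\lim_{N\to\infty}\|y_N\otimes\phi\|_X=\|\phi\|_{L_p}\qquad\text{for every bounded }\phi.
$$
\end{lemma}

\begin{proof}
We may assume that $\phi=\phi^*$. Note that $y\otimes\chi_{[0,1/N]}$ is equimeasurable with $\sigma_{1/N}y$.

If $\mu_X=0$, choose $y_N$ with $\|y_N\|_X=1$ and $\|\sigma_{1/N}y_N\|_X\ge1-1/N$. Then
$$
(1-1/N)\,\phi(1/N)\le\|y_N\otimes\phi\|_X\le\|\phi\|_{L_\infty},
$$
and the assertion follows.

If $\nu_X=1$, choose for $N\ge2$ a simple function $x\ge0$ with $\|\sigma_Nx\|_X=1$ and $\|x\|_X\le1/(N-1)$. Put $y_N=\sigma_Nx$. Since $\sigma_{1/N}y_N\le x$, we have $\|\sigma_{1/N}y_N\|_X\le1/(N-1)$. Let $\psi\ge0$ be constant on each interval $((i-1)/N,i/N)$. Then
$$
\|\psi\|_{L_1}\le\|y_N\otimes\psi\|_X\le\frac{N}{N-1}\|\psi\|_{L_1}.
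$$
Here the upper bound is the triangle inequality, and the lower bound follows by averaging over the cyclic shifts of the values of $\psi$. Finally, $\phi$ lies between two such step functions whose integrals differ by at most $\|\phi\|_{L_\infty}/N$.
\end{proof}

\begin{theorem}\label{t3}
Let $\G$ be a homogeneous group, $C>0$, and let $X$ be a symmetric space with a trivial Boyd index which is separable or has the Fatou property. Then the inequality
\begin{equation}\label{ineqX}
\|B\nabla u\|_X\le C\|A\nabla u\|_X,\qquad u\in C_0^\infty(\Omega),
\end{equation}
holds if and only if $|Bv|\le C|Av|$ for all $v\in E$.
\end{theorem}

\begin{proof}
Only the necessity needs a proof. Assume \eqref{ineqX}. We claim that for every simple function $y\ge0$ and every $u\in C_0^\infty(\Omega)$,
\begin{equation}\label{transfer}
\|y\otimes B\nabla u\|_X\le C\|y\otimes A\nabla u\|_X.
\end{equation}
Let $y$ take the values $c_m$ on sets of measure $t_m>0$, and cut $\Omega$ into boxes $Q_m$ with $|Q_m|=t_m$. Given $0<\theta<1$, use Lemma~\ref{l1} to fill each $Q_m$, up to the proportion $\theta$, with dilations and translations of $u$. Call the resulting function $w_m$, and put $w=\sum_mc_mw_m$. Then
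$$
|A\nabla w|^*\le|y\otimes A\nabla u|^*,\qquad
|B\nabla w|^*\ge\sigma_{1-\theta}\bigl(|y\otimes B\nabla u|^*\bigr).
$$
Since $\|\sigma_{1-\theta}x\|_X\ge(1-\theta)\|x\|_X$, we get \eqref{transfer} by applying \eqref{ineqX} to $w$ and letting $\theta\to0$.

By \eqref{transfer} and Lemma~\ref{l4}, inequality \eqref{ineqX} holds with the same constant in $L_1$ or in $L_\infty$. In the first case Theorem~\ref{t2} applies.

In the second case we use the duality argument of de Leeuw and Mirkil \cite{dLM}. Let $\ell\in Z^*$ have norm one. The functional $A\nabla u\mapsto\ell(B\nabla u(0))$ is well defined on a subspace of $C_0(\Omega;Y)$ and has norm at most $C$. Hence there is a $Y^*$-valued measure $\lambda$ on $\Omega$ of total variation at most $C$ such that
$$
\ell(B\nabla u(0))=\int_\Omega\langle A\nabla u,d\lambda\rangle,\qquad u\in C_0^\infty(\Omega).
$$
Replace $u$ by $V_{0,r}u$ and let $r\to0$. By \eqref{copy}, the left-hand side does not change, while the right-hand side tends to $\langle A\nabla u(0),\lambda(\{0\})\rangle$ by dominated convergence. Thus $|B\nabla u(0)|\le C|A\nabla u(0)|$. It remains to recall that $\nabla u(0)$ is an arbitrary vector of $E$.
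\end{proof}

An operator $A\nabla$ on $(\R^d,+)$ is called \emph{quasi-elliptic} if its complexified symbol $a(\xi)$ is injective for every $\xi\in\R^d\setminus\{0\}$. Examples are the heat operator and the symmetric gradient. For such operators the assumption on the indices in Theorem~\ref{t3} cannot be weakened.

\begin{corollary}\label{c4}
Let $A\nabla$ be a quasi-elliptic operator on $\R^d$, and suppose that $B$ is not of the form $LA$. Let $X$ be a symmetric space which is separable or has the Fatou property. Then \eqref{ineqX} holds with some constant if and only if $0<\mu_X\le\nu_X<1$.
\end{corollary}

\begin{proof}
The necessity follows from Theorem~\ref{t3}. For the converse, let $b(\xi)$ be the symbol of $B\nabla$, and fix an inner product in $Y$. The Fourier multiplier $m=b(a^*a)^{-1}a^*$ takes $A\nabla u$ to $B\nabla u$. It is smooth away from the origin and invariant under the dilations $\delta_r$. The same is true of each function $\xi^\beta\partial^\beta m(\xi)$, and so all these functions are bounded. By the Marcinkiewicz multiplier theorem \cite[Chapter~IV, \S\,6]{St}, $m$ is bounded in $L_p(\R^d)$ for $1<p<\infty$. Composing it with extension by zero and restriction to $\Omega$, we get an operator bounded in all these spaces $L_p(\Omega)$. By Boyd's interpolation theorem \cite[Theorem~2.b.11]{LT}, it is bounded in $X$.
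\end{proof}

\section{Integrable derivatives in anisotropic Sobolev spaces}\label{Sob}

In this section $\G=(\R^d,+)$ and all functions are scalar. A finite nonempty set $S\subset\Z_+^d$ is called a \emph{smoothness} if, together with each $\beta$, it contains all $\tilde\beta\in\Z_+^d$ with $\tilde\beta\le\beta$ coordinatewise. The Sobolev space $W_1^S(\R^d)$ is the completion of $C_0^\infty(\R^d)$ in the norm
$$
\|u\|_{W_1^S}=\sum_{\beta\in S}\|\partial^\beta u\|_{L_1}.
$$
For $I\subset\{1,\dots,d\}$ we write $\beta^I=(\beta_i)_{i\in I}$.

\begin{definition}\label{d2}
A multi-index $\alpha$ is enclosed by $S$ if either $\alpha\in S$, or there is a nonempty set $I\subset\{1,\dots,d\}$ such that $\alpha^I$ is an interior point, in $\R^I$, of the convex hull of the set
\begin{equation}\label{section}
\{\beta^I:\ \beta\in S,\ \beta_i=\alpha_i\text{ for all } i\notin I\}.
\end{equation}
\end{definition}

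This condition comes from Boman's work \cite{Bo} on estimates in the uniform norm. The sufficiency in the next theorem is classical, and the new part is the necessity.

\begin{theorem}\label{t4}
Let $S$ be a smoothness and $\alpha\in\Z_+^d$. The inequality
\begin{equation}\label{sob}
\|\partial^\alpha u\|_{L_1}\le C\|u\|_{W_1^S},\qquad u\in C_0^\infty(\R^d),
\end{equation}
holds with some constant if and only if $\alpha$ is enclosed by $S$.
\end{theorem}

\begin{proof}
Assume \eqref{sob}. We argue by induction on $d$. If $\alpha$ is an interior point of the convex hull of $S$, there is nothing to prove. Otherwise, we claim that the variables can be split as $x=(x',x'')$, with $x'$ nonempty, so that the following holds for the corresponding splitting of multi-indices. For every $\eps>0$ there is a test function $\phi(x')$ with
\begin{equation}\label{select}
\|\partial^{\alpha'}\phi\|_{L_1}=1,\qquad
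\|\partial^{\beta'}\phi\|_{L_1}<\eps\quad\text{for all }\beta\in S\text{ with }\beta'\ne\alpha'.
\end{equation}

If $\alpha_i=0$ for some $i$, take $x'=x_i$ and $\phi(x_i)=t\phi_0(tx_i)$, where $\|\phi_0\|_{L_1}=1$ and $t$ is small.

Now let all $\alpha_i$ be positive. There is a vector $\omega\ne0$ such that $\langle\omega,\beta\rangle\le\langle\omega,\alpha\rangle$ for all $\beta\in S$. Let $\gamma_i=\max(\omega_i,0)$. Since $0\in S$, we have $\langle\omega,\alpha\rangle\ge0$, and hence $\gamma\ne0$. For $\beta\in S$, replace by zero the coordinates $\beta_i$ with $\omega_i<0$. The resulting multi-index $\tilde\beta$ belongs to $S$, and so
$$
\langle\gamma,\beta\rangle=\langle\omega,\tilde\beta\rangle\le\langle\omega,\alpha\rangle\le\langle\gamma,\alpha\rangle=:k.
$$
Let $x'$ consist of the variables $x_i$ with $\gamma_i>0$. Theorem~\ref{t2}, applied in these variables with the weights $\gamma'$ and the degree $k>0$, gives a function $\phi$ that satisfies \eqref{select} for the multi-indices with $\langle\gamma',\beta'\rangle=k$. By \eqref{lower}, a dilation takes care of those with $\langle\gamma',\beta'\rangle<k$. This proves the claim.

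If $x''$ is empty, then \eqref{sob} and \eqref{select} force $\alpha\in S$. Otherwise, apply \eqref{sob} to the tensor product $\phi(x')w(x'')$ and let $\eps\to0$. We obtain
$$
\|\partial^{\alpha''}w\|_{L_1}\le C\sum_{\beta''\in S''}\|\partial^{\beta''}w\|_{L_1},
\qquad S''=\{\beta'':(\alpha',\beta'')\in S\},
$$
for all test functions $w$. In particular, $S''$ is nonempty, and therefore it is a smoothness in fewer variables. By the induction hypothesis, $\alpha''$ is enclosed by $S''$. Then $\alpha$ is enclosed by $S$, with the same set $I$.

Conversely, let $\alpha\notin S$ be enclosed by $S$. Denote the set \eqref{section} by $\Sigma$ and put $a=\alpha^I$. For $b\in\Sigma$ consider the function
$$
m_b(\eta)=\eta^{a+b}\Big/\sum_{c\in\Sigma}\eta^{2c},
$$
defined off the coordinate hyperplanes of $\R^I$. Since $\eta^a=\sum_{b\in\Sigma}m_b(\eta)\eta^b$, it is enough to show that each $m_b$ coincides almost everywhere with the Fourier transform of an integrable function. Indeed, $\partial^\alpha u$ is then a sum of convolutions, in the variables from $I$, of integrable kernels with derivatives $\partial^\beta u$, $\beta\in S$.

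For $j\in\Z^I$ write $2^j\eta=(2^{j_i}\eta_i)_{i\in I}$. Take a smooth function $\varphi$ supported in $\{\eta:1/2\le|\eta_i|\le2,\ i\in I\}$ such that $\sum_j\varphi(2^{-j}\eta)=1$ off the coordinate hyperplanes. Put $M(j)=\max_{c\in\Sigma}\langle j,c\rangle$. As $a$ is an interior point, $M(j)-\langle j,a\rangle\ge\theta|j|$ for some $\theta>0$. The denominator of $m_b(2^j\eta)$ is $2^{2M(j)}$ times a sum of even monomials whose coefficients lie in $[0,1]$, one of them being equal to $1$. Hence the derivatives of $\varphi(\eta)m_b(2^j\eta)$ of any fixed order are bounded by a constant multiple of
$$
2^{\langle j,a+b\rangle-2M(j)}\le2^{-\theta|j|}.
$$
Therefore $\varphi(2^{-j}\eta)m_b(\eta)$ is the Fourier transform of a function whose $L_1$-norm is $O(2^{-\theta|j|})$. Summation over $j$ finishes the proof.
\end{proof}

\begin{corollary}\label{c5}
A constant coefficient operator $R(\partial)$ acts boundedly from $W_1^S(\R^d)$ into $L_1(\R^d)$ if and only if the exponent of every monomial occurring in $R$ is enclosed by $S$.
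\end{corollary}

\begin{proof}
Each dilation of the coordinates is an isomorphism of $W_1^S$ and of $L_1$. So the polynomials that give bounded operators form a linear space invariant under the substitutions $\xi\mapsto(t_1\xi_1,\dots,t_d\xi_d)$, $t_i>0$. Every monomial of $R$ is a finite linear combination of such dilates of $R$. Now apply Theorem~\ref{t4}.
\end{proof}

\section{Appendix}

Theorem~\ref{t1} has a dual form that describes all positively homogeneous integrands which are nonnegative on homogeneous gradients in the mean. In the isotropic commutative case this description is due to Kirchheim and Kristensen \cite{KK}.

\begin{proposition}\label{p1}
Let $\G$ be a homogeneous group, and let $F:E\to\R$ be continuous and positively homogeneous. Then
\begin{equation}\label{pos}
\int_\Omega F(\nabla u)\,dx\ge0\qquad\text{for all }u\in C_0^\infty(\Omega)
\end{equation}
if and only if there is a linear functional $\ell$ on $E$ with $\ell\le F$.
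\end{proposition}

\begin{proof}
If $\ell\le F$, then \eqref{pos} holds because $\nabla u$ has zero mean.

Conversely, assume \eqref{pos}, and let $v_1+\dots+v_m=0$. Let $h$ take the values $mv_i$ on sets of measure $1/m$. Given $\theta>0$, choose a Lipschitz positively homogeneous function $F_\theta$ with $|F(v)-F_\theta(v)|\le\theta|v|$. For the function $u$ from Theorem~\ref{t1}, relations \eqref{lip} and \eqref{invis} give
$$
0\le\int_\Omega F(\nabla u)\,dx\le\sum_{i=1}^mF(v_i)+\eps\operatorname{Lip}(F_\theta)+\theta(2\Ex|h|+\eps).
$$
Letting $\eps\to0$ and then $\theta\to0$, we get $\sum_iF(v_i)\ge0$. It follows that
$$
\Phi(v)=\inf\Bigl\{\sum_iF(v_i):\ \sum_iv_i=v\Bigr\},
$$
where the infimum is over finite sums, satisfies $-F(-v)\le\Phi(v)\le F(v)$. So $\Phi$ is a finite sublinear functional, and the Hahn--Banach theorem provides a linear functional $\ell\le\Phi\le F$.
\end{proof}

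\begin{remark}\label{r1}
The proofs in \cite{KK} and \cite{KSW} work on the dual side. They pass from $F$ to an envelope, show that the envelope is convex along a set of directions spanning $E$, and then study homogeneous functions with this property. The parity assumption of \cite{KSW} is needed to produce these directions. Our induction can be viewed as a constructive counterpart of the blow-up argument of \cite{KK}. The difference is that a spanning set of directions is never required: by Lemma~\ref{l3}, each new direction has to be available only modulo the coordinates that are corrected later.

The use of anisotropic scaling to isolate a vertex of a Newton polytope is classical. The weights $W_i$ in the proof of Theorem~\ref{t1} are products of Riesz type, akin to those in \cite{KW} and to the laminates in \cite{CFM}.
\end{remark}

\begin{remark}\label{r2}
The positivity of the weights is essential in Lemma~\ref{l1}, where the dilations must shrink a box to a point. This is why Theorem~\ref{t4} is stated for smoothnesses, whereas Boman's theorem concerns arbitrary finite sets of multi-indices. For example, the inequality
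$$
\|\partial_1\partial_2u\|_{L_1}\le C\bigl(\|u\|_{L_1}+\|\partial_1^2\partial_2^2u\|_{L_1}\bigr)
$$
is invariant only under dilations with weights of opposite signs, and our method does not decide whether it holds.
\end{remark}

\end{document}
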